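\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Cor}[subsubsection]{Corollary}
\newtheorem{mainThm}{Theorem}
\renewcommand{\themainThm}{\Alph{mainThm}}
\theoremstyle{remark}
\newtheorem{Eg}[subsubsection]{Example}
\newtheorem{Rem}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ms}[1]{\mathsf{#1}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\HT}{\pi_{\mathrm{HT}}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Zb}{\overline{Z}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\OG}{\mathrm{OG}}

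\title[$p$-adic modularity of special cycles and CM values]{$p$-adic modularity of special cycles and of CM values on the ordinary locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Kudla--Millson modularity theorem holds $p$-adically for cohomology classes that are defined only near the special cycles. Let $X$ be an $n$-dimensional Shimura variety of type $\mathrm{O}(n,2)$ over a totally real field, and let $p$ be any prime. The special cycles of codimension $g$ with prescribed regular local data at $p$ lie in a closed subset cut out by the Hodge--Tate period map. Integrating any cuspidal coherent class defined near this subset over the cycles gives a $p$-adic Hilbert--Siegel cusp form of genus $g$. For $g=n$, the CM values of an arbitrary cuspidal $p$-adic automorphic function are therefore the Fourier coefficients of a $p$-adic cusp form of genus $n$. This applies to negative powers of Maass--Shimura operators. For $n=2$ it gives $p$-adic Yoshida lifts whose Bessel periods are built from values of anticyclotomic $p$-adic $L$-functions outside the range of interpolation.
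\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Many $p$-adic $L$-functions are built by summing a $p$-adic automorphic form over CM points. For example, the $(-k)$-th power of the $p$-adic Maass--Shimura operator turns an eigenform $h=\sum a_mq^m$ of weight $2k$ into a function
\begin{equation}\label{eq:negative}
f=\sum_{p\nmid m}m^{-k}a_mq^m
\end{equation}
on the ordinary locus. The sums of $f$ over Heegner points are square roots of values of an anticyclotomic $p$-adic $L$-function outside its range of interpolation \cite{BDP}. Graham, van Hoften and Howe \cite{GHH} construct $p$-adic families of Maass--Shimura operators on $\mu$-ordinary Igusa varieties of Hodge type, guided by an analogy between functions on an Igusa variety and $C^\infty$ functions on an adelic quotient. Their theory governs such sums when the CM cycle is fixed and the operator moves. We ask what happens when the function is fixed and the cycle moves through all CM fields.

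In the $C^\infty$ theory the answer is the theta correspondence, which assembles the CM values of a function into an automorphic form on another group. The best known case is Zagier's theorem that the traces of singular moduli are the coefficients of a form of weight $3/2$ \cite{Za,BF}. There is no $p$-adic Haar measure with which to imitate this construction. The geometric modularity theorems in higher dimension \cite{KM,YZZ,BR} do not apply either. They see a special cycle only up to homological or rational equivalence, and the value of a function on a zero-cycle is not invariant under either relation.

We prove that the expected statement nevertheless holds in every dimension. The CM values of any cuspidal $p$-adic automorphic function on an $n$-dimensional orthogonal Shimura variety are the Fourier coefficients of a $p$-adic cusp form of genus $n$ (Theorem \ref{thm:B}). This is the top codimension case of a local form of the Kudla--Millson theorem, which holds in every codimension, at every prime and at every level (Theorem \ref{thm:A}).

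\subsection{Main results}
Let $F$ be a totally real field with a real place $\sigma$. Let $(V,Q)$ be a quadratic space over $F$ that has signature $(n,2)$ at $\sigma$ and is positive definite at the other real places, where $n\geq1$. Put $G=\operatorname{Res}_{F/\Q}\operatorname{GSpin}(V)$. Let $\mc D$ be the space of isotropic lines $z\subset V\otimes_{\sigma}\mathbb C$ with $(z,\bar z)<0$. For neat $K=K^pK_p$ we have the $n$-dimensional Shimura variety
\[
X=X_K=G(\Q)\backslash\mc D\times G(\A_f)/K .
\]
Let $\rho:\Xb\to X^*$ be the map from a smooth projective toroidal compactification to the minimal one. Let $\Delta\subset\Xb$ be the boundary, a simple normal crossings divisor, and put $\Omega^a_c=\Omega^a_{\Xb}(\log\Delta)(-\Delta)$. If $F\neq\Q$, then $X=X^*=\Xb$.

Let $p$ be any prime, let $C=\mathbb C_p$, and fix an isomorphism $\mathbb C\simeq C$. Then $\sigma$ determines a prime $\p\mid p$ of $F$ and an embedding $F_\p\subset C$. We view varieties over $C$ as adic spaces.

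\subsubsection{}
Let $1\leq g\leq n$. For $x\in V^g$ put $Q(x)=\frac12((x_i,x_j))_{i,j}$. For a totally positive definite matrix $T\in\operatorname{Sym}_g(F)$, let $\mc Z(T)$ be the set of connected components of
\[
G(\Q)\backslash\{(z,h,x)\in\mc D\times G(\A_f)\times V^g:\ z\perp x,\ Q(x)=T\}/K .
\]
Each $Z\in\mc Z(T)$ is smooth of dimension $n-g$, and is finite and unramified over $X$. Let $\phi$ be a $K$-invariant Schwartz function on $V(\A_{F,f})^g$. The value $\phi(Z)=\phi(h^{-1}x)$ is nonzero for only finitely many $Z\in\mc Z(T)$, and $\sum_Z\phi(Z)Z$ is Kudla's weighted special cycle \cite{Ku}.

Let $S_\phi\subset V_\p^g$ be the projection of the support of $\phi$. We call $\phi$ \emph{regular} if every element of $S_\phi$ is a linearly independent tuple.

\subsubsection{}
Let $\ms Q\subset\mathbb P(V\otimes_FC)$ be the quadric of isotropic lines, and let $\HT:X^*_{K^p}\to\ms Q$ be the Hodge--Tate period map at infinite level. Let $\mc I_\phi\subset X^*$ be the image of
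\[
\HT^{-1}\{\ell\in\ms Q:\ \ell\perp x\text{ for some }x\in S_\phi\}.
\]
For regular $\phi$, this is the preimage of a profinite family of subquadrics of codimension $g$. The set $\mc I_\phi$ is closed and contains every $Z$ with $\phi(Z)\neq0$ (Lemma \ref{lem:confined}).

Let $\mc U\subset X^*$ be an open neighborhood of $\mc I_\phi$, however small, and let
\[
c\in H^{n-g}(\rho^{-1}\mc U,\Omega_c^{n-g}).
\]
If $\phi(Z)\neq0$, choose a smooth compactification $\Zb$ of $Z$ mapping to $\Xb$. Let $\int_Zc\in C$ be the trace of the pullback of $c$ to $H^{n-g}(\Zb,\Omega^{n-g})$. We study the generating series
\[
\Theta(c,\phi)=\sum_{T\gg0}\Big(\sum_{Z\in\mc Z(T)}\phi(Z)\int_Zc\Big)q^T .
\]

\subsubsection{}
We use Serre's notion of a $p$-adic modular form \cite{Se}. A series $\sum_Ta_Tq^T$ with bounded coefficients in $C$ is a \emph{$p$-adic cusp form of genus $g$, weight $k$ and tame level $M$} if it is a limit, uniformly in $T$, of $q$-expansions of holomorphic Hilbert--Siegel cusp forms $h_j$ of genus $g$ over $F$. Here $h_j$ has level $\Gamma(Mp^{t_j})$ for some $t_j$, and its weight at each real place is a scalar congruent to $k$ modulo $j!$. Half-integral weights refer to the theta multiplier.

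\begin{mainThm}\label{thm:A}
Let $\phi$ be regular. For every open neighborhood $\mc U$ of $\mc I_\phi$ and every $c\in H^{n-g}(\rho^{-1}\mc U,\Omega_c^{n-g})$, the series $\Theta(c,\phi)$ is a $p$-adic cusp form of genus $g$ and weight $1+n/2$. Its tame level can be chosen independently of $\mc U$ and $c$.
\end{mainThm}

\subsubsection{}
Now take $g=n$. Let $X^{\ord}\subset X^*$ be the image of $\HT^{-1}(\ms Q(F_\p))$, the locus of $\mu$-ordinary periods. Consider the functions that are analytic near $X^{\ord}$ and vanish on the boundary. Let $\mc A_K$ be their completion for the supremum norm on $X^{\ord}$. We call its elements \emph{cuspidal $p$-adic automorphic functions}.

If $F=\Q$ and $K_p$ is hyperspecial, then $X^{\ord}$ is the closure of the usual ordinary affinoid. Since overconvergent functions are dense, $\mc A_K$ then consists of all cuspidal functions on that affinoid. By shrinking $K_p$ one also obtains the cuspidal functions on the finite layers of the Igusa tower.

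\begin{mainThm}\label{thm:B}
Let $g=n$, and suppose that $x^\perp\subset V_\p$ is a hyperbolic plane for every $x\in S_\phi$. Then the CM points $Z$ with $\phi(Z)\ne0$ lie in $X^{\ord}$, and for every $f\in\mc A_K$ the series
\[
\Theta(f,\phi)=\sum_{T\gg0}\Big(\sum_{Z\in\mc Z(T)}\phi(Z)f(Z)\Big)q^T
\]
is a $p$-adic cusp form of genus $n$ and weight $1+n/2$, of a tame level independent of $f$.
\end{mainThm}

The function $f$ need not be classical, overconvergent, of finite slope, or a Hecke eigenform. The case $n=2$ already gives a new statement about elliptic curves.

\begin{Cor}\label{cor:yoshida}
Let $f_1,f_2$ be $p$-adic elliptic cusp forms of weight $0$ and level $1$. For a positive definite half-integral $2\times2$ matrix $T$ with $-\det(2T)\in(\Z_p^\times)^2$, put
\[
a_T=\sum_{E_1,E_2}\frac{f_1(E_1)f_2(E_2)}{\#\operatorname{Aut}E_1\cdot\#\operatorname{Aut}E_2}\;\#\{x\in\operatorname{Hom}(E_1,E_2)^2:Q(x)=T\},
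\]
where $E_1,E_2$ run over the elliptic curves over $C$ and $Q$ is the degree. Then $\sum_Ta_Tq^T$ is a $p$-adic Siegel cusp form of genus $2$ and weight $2$.
\end{Cor}

When $f_1$ and $f_2$ are as in \eqref{eq:negative}, the Bessel periods of this form are bilinear in the square-root $p$-adic $L$-values attached to the two eigenforms; see \S\ref{sec:L}.

\begin{Eg}
Let $n=1$, $p=2$ and $f=1/j$. Let $t(d)$ be the sum of $1/j$ over the CM points of the positive definite binary quadratic forms of discriminant $-d$, up to $\operatorname{SL}_2(\Z)$. Theorem \ref{thm:B} says that $\sum_{d\equiv7\,(8)}t(d)q^d$ is a $2$-adic cusp form of weight $3/2$. Modulo $2$ it begins $q^7+q^{15}+q^{23}+q^{39}+q^{55}+q^{63}$, as does $\eta(8\tau)^{21}$.
\end{Eg}

\begin{Rem}
For $\mc U=X^*$, the series $\Theta(c,\phi)$ is a classical form by Kudla--Millson \cite{KM}. Modularity in the Chow group is due to Borcherds, Zhang, Yuan--Zhang--Zhang \cite{YZZ} and Bruinier--Westerholt-Raum \cite{BR}, in the generality treated there. These theorems produce finite-dimensional spaces of series, and ours does not. In Corollary \ref{cor:yoshida}, distinct fundamental discriminants involve disjoint sets of points, so the series span a space of infinite dimension.

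The closest earlier results known to us concern curves. Bruinier--Li \cite{BL} prove modularity in generalized Jacobians with a modulus at a cusp, which recovers the theorems of \cite{Za,BF} on weakly holomorphic functions. Beneish--Darmon--Gehrmann--Roset \cite{BDGR} reprove the Gross--Kohnen--Zagier theorem using $p$-adic uniformization. There the CM points come from a definite quadratic space, which is not the case on the ordinary locus. The papers \cite{LN,Iu} vary classical lifts in $p$-adic families.
\end{Rem}

\begin{Rem}
We do not optimize the tame level, and we do not prove that $\Theta(c,\phi)$ is overconvergent. For $F=\Q$ our proof needs $c$ to be cuspidal.
\end{Rem}

\subsection{Sketch of proof}

\subsubsection{}
Suppose first that $V_\p$ is split and that $n\geq2g+2$. Put $e=n-g$. Let $\mc W$ be the automorphic bundle with fibers $z^\perp/z$. Along a special cycle, the vectors $x_i$ are sections of $\mc W$. Funke and Millson \cite{FM} proved modularity for the cycles weighted by $(x_1\wedge\dots\wedge x_g)^N$. We deduce that every global class in $H^e$ of a certain bundle $\mc E_{N+1}\otimes\mc L$ built from $\mc W$ gives a classical cusp form.

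\subsubsection{}
The Hodge--Tate comparison identifies $\mc W$ with $\HT^*(\ell^\perp/\ell)$. If $S_\phi$ is small, the sections $x$ on the infinitely many different cycles are then all congruent to a single section $v$, defined on a fixed subscheme of a formal model. For highly divisible $N$, the $N$-th powers are congruent to high order. So the Funke--Millson coefficient becomes independent of the cycle, and it can be absorbed into the local class $c$.

It remains to lift the resulting class to a global one. The obstruction lies in $H^{e+1}$. The bundles $\mc E_N$ are not ample, but on the quadric they kill coherent cohomology above degree $e$ when $N$ is large (Lemma \ref{lem:vanishing}). Because the period map is finite modulo $p$, the same holds on the Shimura variety. The key point is that this threshold $e$ is exactly the dimension of the cycles.

\subsubsection{}
In general we replace $V$ by $V\oplus W$, with $W$ definite, and push $c$ forward. This multiplies the series by a theta series, which we then remove using a theta series congruent to $1$ modulo $p$. Thus even Theorem \ref{thm:B}, which is about functions, is proved using higher coherent cohomology.

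Several tools are borrowed. Formal models built from Hodge--Tate coordinates are due to Scholze \cite{Sch}; see also \cite{PS}. Adding a definite space is a device of Borcherds \cite{Bo} and of \cite{YZZ}. Theta series congruent to $1$ are used in \cite{Se,BN}. Lemma \ref{lem:vanishing} is an instance of the familiar notion of partial ampleness.

\subsection{Outline}
In \S\ref{sec:prelim} we prove two vanishing lemmas on a quadric and a bound for trace maps. In \S\ref{sec:shimura} we give a coherent form of the Funke--Millson theorem and construct formal models. Theorem \ref{thm:A} is proved in \S\ref{sec:split} in the split case and in \S\ref{sec:general} in general, where we also deduce Theorem \ref{thm:B} and Corollary \ref{cor:yoshida}. In \S\ref{sec:L} we return to Maass--Shimura operators and $p$-adic $L$-functions.

\subsection{Notation and conventions}
A subspace is \emph{isotropic} if the quadratic form vanishes on it. A quadratic space is \emph{split} if it is a sum of hyperbolic planes. Neatness of $K$ refers to its image in $\operatorname{SO}(V)$. A statement holds for \emph{sufficiently divisible} $N$ if it holds for all positive multiples of some positive integer.

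Shimura varieties, special cycles and automorphic bundles have canonical models over number fields. When we use formal models, we descend to a finite extension $E\subset C$ of $F_\p$, enlarged as needed. Formal models are flat and topologically of finite type over $\mc O_E$. A subscript $\eta$ denotes the generic fiber.

\section{Preliminaries}\label{sec:prelim}
In \S\ref{ss:grass} we introduce the coefficient bundles and prove their positivity properties. In \S\ref{ss:trace} we bound trace maps uniformly.

\subsection{Isotropic Grassmannians}\label{ss:grass}
In this subsection $n$ is even, $n\geq2g+2$ and $e=n-g$.

\subsubsection{}\label{sss:EN}
Let $\mc W$ be a vector bundle of rank $n$ with a nondegenerate quadratic form, over a scheme or formal scheme $S$. Let $a:\OG\to S$ parametrize its isotropic subbundles $Y$ of rank $g$. The map $a$ is smooth and projective, and its geometric fibers are connected flag varieties. Put $\mc O(1)=\det(Y)^{-1}$. By Kempf vanishing, $\mc O(N)$ has no higher direct images for $N\geq0$, and $\mc R_N=a_*\mc O(N)$ is locally free and commutes with base change. Put
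\[
\mc E_N=\mc E_N(\mc W)=\mc R_N^\vee .
\]
A $g$-tuple $x$ of sections of $\mc W$ defines a section $s_x$ of $\mc R_1$, by
\[
s_x(y_1\wedge\dots\wedge y_g)=\det((x_i,y_j))_{i,j}.
\]
We write $s_x^N:\mc E_{N+1}\to\mc E_1$ for the dual of multiplication by $s_x^N$.

Call $\mathbf y=y_1\wedge\dots\wedge y_g$ isotropic if the $y_i$ span an isotropic subspace. In characteristic zero, the Borel--Weil theorem identifies $\mc E_N$ with the subbundle of $(\wedge^g\mc W)^{\otimes N}$ spanned by the tensors $\mathbf y^{\otimes N}$ with $\mathbf y$ isotropic. Then $\mc E_1=\wedge^g\mc W$, because this representation is irreducible, and
\[
s_x^N(\mathbf y^{\otimes(N+1)})=s_x(\mathbf y)^N\,\mathbf y .
\]

\subsubsection{}
Let $\Lambda$ be a split quadratic module of rank $n+2$ over an Artinian local ring. In the next two lemmas, $\ms Q$ is its quadric, $\ell$ is the tautological isotropic line, and $\ms E_N=\mc E_N(\ell^\perp/\ell)$.

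\begin{Lem}\label{lem:vanishing}
Let $\ms M$ be a coherent sheaf on $\ms Q$. For $N\gg0$ and all $i>e$, we have $H^i(\ms Q,\ms E_N\otimes\ms M)=0$.
\end{Lem}

\begin{proof}
Let $d$ be the relative dimension of $a:\OG\to\ms Q$, and let $\omega_a$ be the relative canonical bundle. Relative duality gives $Ra_*(\omega_a(-N))=\ms E_N[-d]$. Since $a$ is flat, the projection formula gives
\[
H^i(\ms Q,\ms E_N\otimes\ms M)=H^{i+d}(\OG,\omega_a(-N)\otimes a^*\ms M).
\]
The scheme $\OG$ parametrizes isotropic flags $\ell\subset\widetilde Y\subset\Lambda$ with $\widetilde Y$ of rank $g+1$. Forgetting $\ell$ gives a $\mathbb P^g$-bundle $b:\OG\to B$, where $\dim B=n+d-g=e+d$. The line bundle $\mc O(-1)=\det\widetilde Y\otimes\ell^{-1}$ is $b$-ample. For $N\gg0$ the sheaf on the right therefore has no higher direct images under $b$. So its cohomology vanishes above degree $e+d$.
\end{proof}

\begin{Lem}\label{lem:contraction}
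Let $v\in\Lambda^g$ be part of a basis, and let $\ms Q_v\subset\ms Q$ be the subscheme where $\ell\perp v$. Then $\dim\ms Q_v=e$. For every $N\geq0$ and every coherent sheaf $\ms M$ on $\ms Q_v$, the complex
\[
\big[\ms E_{N+1}\otimes\ms M\xrightarrow{\ s_v^N\ }\ms E_1\otimes\ms M\big],
\]
placed in degrees $0$ and $1$, has no hypercohomology in degree $e+1$.
\end{Lem}

\begin{proof}
The reduction of $v^\perp$ has dimension $n+2-g>(n+2)/2$, so it is not isotropic. Hence $\dim\ms Q_v=e$.

Let $\ell$ be a geometric point of $\ms Q_v$ that is not contained in the span of $v$. The $v_i$ then span a subspace $A$ of dimension $g$ in $\ell^\perp/\ell$. The quadric of $\ell^\perp/\ell$ is homogeneous of dimension $n-2$. Inside it, the section by $A^\perp$ has dimension $n-g-2$, and the projectivization of an isotropic $g$-plane $Y$ has dimension $g-1$. These add up to $n-3$. By Kleiman's theorem on the dimension of general translates, some $Y$ satisfies $Y\cap A^\perp=0$. So $s_v$ is nonzero on the integral variety $a^{-1}(\ell)$. Multiplication by $s_v^N$ is therefore injective at $\ell$, and its dual is surjective.

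Thus the cokernel of the map in the statement is supported in dimension at most $g-1<e$, and it has no $H^e$. The kernel has no $H^{e+1}$, because $\dim\ms Q_v=e$.
\end{proof}

\subsection{Integrality of traces}\label{ss:trace}

\begin{Lem}\label{lem:trace}
Let $\mf X$ be a formal model of a smooth projective variety over $E$. Let $\mc G$ be a coherent sheaf on $\mf X$ with a map $\mc G_\eta\to\Omega^e$. There is an integer $\beta$ with the following property. Let $E'/E$ be finite, and let $\mf Z$ be the completion of a normal flat projective $\mc O_{E'}$-scheme whose generic fiber is smooth of dimension $e$. Then for every $u:\mf Z\to\mf X$, the composite
\[
H^e(\mf Z,u^*\mc G)\to H^e(\mf Z_\eta,\Omega^e)\xrightarrow{\operatorname{tr}}E'
\]
has image in $p^{-\beta}\mc O_{E'}$.
\end{Lem}

\begin{proof}
For some $\beta$, the given map multiplied by $p^\beta$ extends to a map $\mc G\to\Omega^e_{\mf X/\mc O_E}$. It therefore suffices to show that the trace is integral on $H^e(\mf Z,\Omega^e_{\mf Z/\mc O_{E'}})$. By formal GAGA we may work with the projective scheme. Its regular locus is a local complete intersection over $\mc O_{E'}$. On that locus there is a canonical map from $\Omega^e$ to the relative dualizing sheaf \cite[Corollary 6.4.13]{Liu}. This map extends everywhere, because the dualizing sheaf is reflexive and the singular locus has codimension at least $2$. The trace on $H^e$ of the dualizing sheaf takes values in $\mc O_{E'}$.
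\end{proof}

\section{Shimura varieties and special cycles}\label{sec:shimura}
In \S\ref{ss:bundles} and \S\ref{ss:FM} we derive the archimedean input. In \S\ref{ss:HT} we recall the Hodge--Tate period map, and in \S\ref{ss:models} we approximate it at finite level.

\subsection{Automorphic bundles}\label{ss:bundles}
The representation $V\otimes_\sigma\mathbb C$ defines a local system $\mathbb V$ on $X$. It is a summand of a polarizable variation of Hodge structure of weight $0$. Its Hodge filtration is given by $\Fil^1=z$ and $\Fil^0=z^\perp$. The canonical extension to $\Xb$ has graded pieces $\omega$, $\mc W$ and $\omega^{-1}$, in degrees $1$, $0$ and $-1$. Here $\mc W$ is a quadratic bundle of rank $n$.

The Kodaira--Spencer isomorphism is $\Omega^1(\log\Delta)=\mc W\otimes\omega$; see \cite{Mu}. Under it, the Higgs field $\mc W\to\Omega^1(\log\Delta)\otimes\omega^{-1}=\mc W$ is the identity, up to sign. Put $e=n-g$. Contraction with a volume form identifies
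\begin{equation}\label{eq:KS}
\Omega^e_c=\wedge^g\mc W\otimes\mc L,\qquad\mc L=\det\mc W\otimes\omega^e(-\Delta).
\end{equation}

On a special cycle $Z$, the vectors $x_i$ are flat sections of $\Fil^0$. We always choose $\Zb$ projective with normal crossings boundary. The local monodromies are unipotent, so the canonical extension commutes with pullback to $\Zb$, and the $x_i$ extend to $\Zb$. We also write $x_i$ for the resulting sections of $\mc W$. The conormal bundle of $Z$ is spanned by the $x_i\otimes\omega$.

\subsection{Cycles with coefficients}\label{ss:FM}
In this subsection $n$ is even and $n\geq2g+2$. For $N\geq1$, let $\mathbb H_N\subset(\wedge^g\mathbb V)^{\otimes N}$ be spanned by the tensors $\mathbf y^{\otimes N}$ with $\mathbf y$ isotropic. This is the local system of highest weight $(N^g,0,\dots,0)$. Let $k_N$ be the weight that equals $1+n/2+N$ at $\sigma$ and $1+n/2$ at the other real places.

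\begin{Thm}[Funke--Millson]\label{thm:FM}
For $\xi\in H^{2e}_c(X(\mathbb C),\mathbb H_N)$, the series
\[
\sum_{T\gg0}\Big(\sum_{Z\in\mc Z(T)}\phi(Z)\int_{Z(\mathbb C)}\big(\xi,(x_1\wedge\dots\wedge x_g)^{\otimes N}\big)\Big)q^T
\]
is a holomorphic cusp form of weight $k_N$. Its level depends only on $\phi$.
\end{Thm}

This is \cite[Theorems 1.1, 1.2 and Example 1.3]{FM}, proved over totally real fields in \S7 there. One applies it to each connected component and each lattice coset. The level is that of the theta kernel. In particular, the tame level stays bounded when $\phi$ is multiplied by locally constant functions on $V_\p^g$.

For $c\in H^e(\Xb,\mc E_{N+1}\otimes\mc L)$, applying $s_x^N$ on $\Zb$ and then \eqref{eq:KS} gives a class in $H^e(\Zb,\Omega^e)$. We write $\int_Zs_x^Nc$ for its trace.

\begin{Prop}\label{prop:coherentFM}
For $c\in H^e(\Xb,\mc E_{N+1}\otimes\mc L)$, the series
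\[
\Theta_N(c,\phi)=\sum_{T\gg0}\Big(\sum_{Z\in\mc Z(T)}\phi(Z)\int_Zs_x^Nc\Big)q^T
\]
is a holomorphic cusp form of weight $k_N$, of the level in Theorem \ref{thm:FM}.
\end{Prop}

\begin{proof}
Let $\mc H$ be the canonical extension of $\mathbb H_N$. The complex $\mathrm{DR}=\Omega^\bullet_c\otimes\mc H$ computes $H^*_c(X(\mathbb C),\mathbb H_N)$, and its Hodge spectral sequence degenerates \cite{Sa}. The complex $\gr^e\mathrm{DR}$ has the term $\Omega^e_c\otimes\gr^0\mc H$ in degree $e$, and its differential is the Higgs field.

Using \eqref{eq:KS}, define
\[
j:\mc E_{N+1}\otimes\mc L\to\Omega^e_c\otimes\gr^0\mc H,\qquad\mathbf y^{\otimes(N+1)}\otimes l\mapsto(\mathbf y\otimes l)\otimes\mathbf y^{\otimes N}.
\]
We claim that the Higgs field kills the image of $j$. Let $Y$ be the span of the $y_i$. The Higgs field of $\mathbf y^{\otimes N}$ is a sum of terms, each containing a one-form in $y_i\otimes\omega$ for some $i$. The $e$-form $\mathbf y\otimes l$ lies in $\wedge^e(Y^\perp\otimes\omega)$. Since $y_i\in Y^\perp$ and $\dim Y^\perp=e$, all the wedge products vanish. This proves the claim.

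Hence $j(c)$ defines a class in $\mathbb H^{2e}(\Xb,\gr^e\mathrm{DR})$. By degeneration, it lifts to some $\xi\in\Fil^eH_c^{2e}(X(\mathbb C),\mathbb H_N)$. Pulling back to $\Zb$ and pairing with the flat section $(x_1\wedge\dots\wedge x_g)^{\otimes N}$ of $\Fil^0$ is a filtered map from $\mathrm{DR}$ to $\Omega^\bullet_{\Zb}$. On $\gr^e$ it sends $j(c)$ to $s_x^Nc$. So the integrals in Theorem \ref{thm:FM} equal $\int_Zs_x^Nc$, up to a factor $\pm(2\pi i)^e$ that does not depend on $Z$.
\end{proof}

\subsection{The Hodge--Tate period map}\label{ss:HT}
We use the following facts, for arbitrary $V$ and $p$. For Hodge type, which covers $F=\Q$, they are proved in \cite{Sch,CS,PS,Lan}; see \cite[\S4.4]{BP} for an account. For $F\neq\Q$ the variety is projective and of abelian type, and the facts follow from the Hodge type case by passing to finite quotients of connected components \cite{Sh}. For the functoriality, see also \cite{DLLZ}.

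\begin{enumerate}
\item[(H1)] The map $\HT:X^*_{K^p}\to\ms Q$ is $G(\Q_p)$-equivariant, and $\ms Q$ has a basis of \emph{good} affinoid opens $U$. This means that, for small $K_p$, the set $\HT^{-1}(U)$ is the preimage of an affinoid open $U_K\subset X^*_K$, and that the pullback of any function on $U$ is a uniform limit of functions on the $U_K$. Rational subsets and $G(\Q_p)$-translates of good opens are good.
\item[(H2)] For a cofinal set of cone decompositions, the toroidal tower has a perfectoid limit $\Xb_{K^p}$. It is covered by affinoids on which the functions from finite level are dense. On it there is a canonical isometry $\HT^*(\ell^\perp/\ell)\simeq\mc W$.
\item[(H3)] The period map, and the isometry over the open Shimura variety, are compatible with Hecke translations and with morphisms of Shimura data.
\end{enumerate}

Apply (H3) to $\operatorname{GSpin}(x^\perp)\subset\operatorname{GSpin}(V)$, a subgroup that fixes each $x_i$. We find that at a point $[z,h]$ of infinite level with $z\perp x$ and $Q(x)\gg0$,
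\begin{equation}\label{eq:special}
\HT([z,h])\perp h_\p^{-1}x,\quad\text{and the isometry sends }h_\p^{-1}x_i\text{ to }x_i\in\mc W .
\end{equation}

\begin{Lem}\label{lem:confined}
The set $\mc I_\phi$ is closed. It contains the image of $\Zb$ whenever $\phi(Z)\neq0$.
\end{Lem}

\begin{proof}
Fix a norm on $V\otimes_FC$. Since $S_\phi$ is compact, the real-valued function
\[
\ell\mapsto\min_{x\in S_\phi}\max_i|(\ell,x_i)|/\|\ell\|,
\]
computed at the rank one generization, is continuous on $\ms Q$. Its zero set is closed and $K_p$-stable, so $\mc I_\phi$ is closed. By \eqref{eq:special}, $\mc I_\phi$ contains the images of the classical points of $Z$, and these are dense in $\Zb$.
\end{proof}

\subsection{Formal models}\label{ss:models}
Suppose that $V_\p$ is split. Let $\Lambda\subset V_\p$ be the lattice spanned by a hyperbolic basis $(\epsilon_{\pm i})$. It gives a smooth model of $\ms Q$ and an integral structure on $\ell^\perp/\ell$. We write $\ms Q_r$ for the quadric over $\mc O_E/p^r$.

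\begin{Prop}\label{prop:model}
Let $r\geq1$. After shrinking $K_p$ and refining the cone decomposition, there is a morphism $\rho:\mf X\to\mf X^*$ of proper formal models of $\Xb\to X^*$, together with:
\begin{enumerate}
\item a finite morphism $\pi_r:\mf X^*/p^r\to\ms Q_r$;
\item a nondegenerate quadratic bundle $\mf W$ on $\mf X$ with generic fiber $\mc W$, and an isometry $\mf W/p^r\simeq(\pi_r\rho)^*(\ell^\perp/\ell)$;
\item a $\rho$-ample invertible ideal $\mc N\subset\mc O_{\mf X}$ whose generic fiber is the unit ideal on $X$.
\end{enumerate}
At every $C$-point of infinite level, the isometry of (H2) matches the two integral structures, and the maps in (1) and (2) are the reductions modulo $p^r$ of $\HT$ and of that isometry.
\end{Prop}

\begin{proof}
(1) Let $U_i\subset\ms Q$ be the locus where $|(\ell,\epsilon_j)|\leq|(\ell,\epsilon_i)|$ for all $j$. It is a closed unit polydisc centered at the line spanned by $\epsilon_{-i}$. The rational torus acting on the plane $\langle\epsilon_i,\epsilon_{-i}\rangle$ carries it to arbitrarily small concentric polydiscs. These are good, so $U_i$ is good by (H1).

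Shrink $K_p$, and choose $u_{ij}\in\mc O^+(U_{i,K})$ congruent to $(\ell,\epsilon_j)/(\ell,\epsilon_i)$ modulo $p^r$. The finitely many affinoids and approximations may be taken to be defined over $E$. We have $U_{i,K}\cap U_{j,K}=\{|u_{ij}|=1\}$, so the formal schemes $\operatorname{Spf}\mc O^+(U_{i,K})$ glue to a normal model $\mf X^*$. Congruences in these rings can be tested on points of infinite level. So the $u_{ij}$ satisfy, modulo $p^r$, the relations among the coordinates of the quadric. They define an affine morphism $\pi_r$. The model $\mf X^*$ is proper because its generic fiber is, and so $\pi_r$ is finite.

(2) Cover $\Xb_{K^p}$ by finitely many affinoids as in (H2), each mapping to some $U_i$. On $U_i$ the bundle $\ell^\perp/\ell$ has an integral basis. After shrinking $K_p$, we can approximate the image of this basis in $\mc W$ by sections of finite level, with error in $p^r$ times its $\mc O^+$-span. The approximations are again bases. Their transition matrices, and the coefficients of the quadratic form in these bases, are power-bounded. Modulo $p^r$ they are the pullbacks under $\pi_r\rho$ of those of $\ell^\perp/\ell$. By Raynaud's theory there is a normal model over $\mf X^*$ on which the cover is formal. The bases define $\mf W$ on it, and hence on any model mapping to it.

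(3) Pass to a smooth projective refinement $\Xb$. It is the normalized blow-up of $X^*$ in an ideal supported on the boundary \cite[Chapter IV]{AMRT}. Hence it is the blow-up of $X^*$ in the integral closure of a power of that ideal. Extend this last ideal to $\mf X^*$ and blow it up. The result is a model of $\Xb$, and some admissible blow-up $\mf X$ of it maps to the model in (2). A suitable product of powers of the two exceptional ideals gives $\mc N$.
\end{proof}

\section{Modularity in the split case}\label{sec:split}
Throughout this section, $V_\p$ is split, $n\geq2g+2$ and $e=n-g$. In \S\ref{ss:local} we localize the problem. In \S\ref{ss:lift} we lift local classes to global ones, and in \S\ref{ss:approx} we compare their integrals.

Fix a regular $\phi$. Fix also a tame level $M$ that works in Theorem \ref{thm:FM} for all products of $\phi$ with locally constant functions on $V_\p^g$. Let $\mc P$ be the set of bounded series $\Theta$ with the following property: for every $\delta>0$ and all sufficiently divisible $N$, the series $\Theta$ is within $\delta$ of a cusp form of weight $k_N$ and tame level $M$. This is a $C$-vector space, and it is closed under uniform limits.

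\begin{Thm}\label{thm:split}
For $\mc U$ and $c$ as in Theorem \ref{thm:A}, we have $\Theta(c,\phi)\in\mc P$.
\end{Thm}

\subsection{Localization}\label{ss:local}

\subsubsection{}
Passing to a normal open subgroup of $K$ multiplies $\Theta(c,\phi)$ by the degree of the covering, because the cycles pull back to the cycles. Refining the cone decomposition does not change the series. We may therefore do both freely.

Let $x_0\in S_\phi$. By regularity, there is a $\gamma\in\operatorname{GL}_g(F_\p)$ such that $v=x_0\gamma$ is part of a basis of $\Lambda$. Let $\|\cdot\|$ be the norm defined by $\Lambda$. For $r\geq1$, consider the quasi-compact open set
\begin{equation}\label{eq:tube}
\HT^{-1}\{\ell:\ |(\ell,v_i)|\leq|p|^r\|\ell\|\text{ for all }i\}.
\end{equation}
These sets decrease with $r$, and their intersection lies over $\mc I_\phi$. By compactness of the constructible topology, one of them lies over $\mc U$. For this $r$, the set $\{x:x\gamma\equiv v\bmod p^r\Lambda^g\}$ is a compact open neighborhood of $x_0$.

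Finitely many such neighborhoods cover $S_\phi$. Decompose $\phi$ accordingly and shrink $K_p$. We may then assume that
\begin{equation}\label{eq:support}
x\gamma\equiv v\pmod{p^r\Lambda^g}\qquad\text{for all }x\in S_\phi,
\end{equation}
and that the preimage of $\mc U$ at infinite level is exactly \eqref{eq:tube}. We apply Proposition \ref{prop:model} with this $r$.

\subsubsection{}
From now on $\mc E_N=\mc E_N(\mf W)$ and $\pi=\pi_r\rho:\mf X/p^r\to\ms Q_r$. Thus $\mc E_N/p^r=\pi^*\ms E_N$. Let $\mc J\subset\mc O_{\mf X}$ be the ideal of $\pi^{-1}(\ms Q_v)$, where $\ms Q_v\subset\ms Q_r$ is as in Lemma \ref{lem:contraction}. It contains $p^r$.

\begin{Lem}\label{lem:F}
There is a coherent $p$-torsion free sheaf $\mc F$ on $\mf X$ with the following properties.
\begin{enumerate}
\item We have $\mc F_\eta\subset\mc L$, with equality on $X$.
\item For every $m\geq0$, the sheaves $\mc J^m\mc F/p^r\mc J^m\mc F$ and $\mc J^m\mc F/\mc J^{m+1}\mc F$ have no higher direct images under $\pi$.
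\end{enumerate}
\end{Lem}

\begin{proof}
Let $\mc F_0$ be a coherent $p$-torsion free model of $\mc L$, and put $\mc F=\mc F_0\otimes\mc N^\nu$. Then (1) holds for all $\nu\geq0$. The line bundle $\mc N$ is $\pi$-ample, because $\pi_r$ is finite.

Let $U\subset\ms Q_r$ be an affine open on which $\ell$ is trivial. Its preimage in $\mf X^*$ is affine. So over $U$, the ideal $\mc J$ is generated by $p^r$ and $g$ further functions. For either family in (2), the direct sum over $m$ is therefore a coherent sheaf on $\pi^{-1}(U)\times\mathbb A^{g+1}$. This scheme is projective over $U\times\mathbb A^{g+1}$. For $\nu\gg0$, Serre vanishing gives (2) for all $m$ at once.
\end{proof}

Put $\mc G=\mc E_1\otimes\mc F$. By \eqref{eq:KS} we have $\mc G_\eta\subset\Omega^e_c$, with equality on $X$.

\subsection{Lifting cohomology classes}\label{ss:lift}
On $\ms Q_v$, the $v_i$ are sections of $\ell^\perp/\ell$. They give a section $s_v$ of $\mc R_1/\mc J\mc R_1$. Let $m\geq1$. If $N$ is sufficiently divisible, then $\binom Ni\in p^{rm}\Z_p$ for $0<i<m$. In that case any two local lifts of $s_v$ have $N$-th powers that are congruent modulo $\mc J^m$. We obtain a well defined map $s_v^N:\mc E_{N+1}/\mc J^m\mc E_{N+1}\to\mc E_1/\mc J^m\mc E_1$.

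\begin{Prop}\label{prop:lift}
Let $m\geq1$. For sufficiently divisible $N$, both of the maps
\[
H^e(\mf X,\mc E_{N+1}\otimes\mc F)\to H^e(\mf X,\mc E_{N+1}\otimes\mc F/\mc J^m\mc F)\xrightarrow{\ s_v^N\ }H^e(\mf X,\mc G/\mc J^m\mc G)
\]
are surjective.
\end{Prop}

\begin{proof}
The cokernel of the first map embeds in the finite $\mc O_E$-module
\[
H=H^{e+1}(\mf X,\mc E_{N+1}\otimes\mc J^m\mc F).
\]
The sheaf $\mc J^m\mc F$ is $p$-torsion free. So by Lemma \ref{lem:F} and the projection formula, $H/p^rH$ embeds in
\[
H^{e+1}\big(\ms Q_r,\ms E_{N+1}\otimes\pi_*(\mc J^m\mc F/p^r\mc J^m\mc F)\big).
\]
This group vanishes for $N\gg0$ by Lemma \ref{lem:vanishing}. Then $H=0$ by Nakayama's lemma.

The cokernel of the second map embeds in the hypercohomology, in degree $e+1$, of the complex
\[
\big[\mc E_{N+1}\otimes\mc F/\mc J^m\mc F\to\mc E_1\otimes\mc F/\mc J^m\mc F\big].
\]
Filter this complex by the powers of $\mc J$. By Lemma \ref{lem:F}, the derived pushforward of its $i$-th graded piece is the complex of Lemma \ref{lem:contraction}, with $\ms M=\pi_*(\mc J^i\mc F/\mc J^{i+1}\mc F)$. So this hypercohomology vanishes.
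\end{proof}

\subsection{Approximation by cusp forms}\label{ss:approx}

\subsubsection{}
Since $\dim\ms Q_v=e$, after enlarging $E$ there are linear forms $\lambda_0,\dots,\lambda_e$ with no common zero on $\ms Q_v$. Let $\mf U_j\subset\mf X^*$ be the affine open $\pi_r^{-1}\{\lambda_j\neq0\}$, and put $\mc U_j=\mc U\cap\mf U_{j,\eta}$. The $\mc U_j$ cover $\mc U$. Each $\mc U_j$ is a Weierstrass domain in $\mf U_{j,\eta}$: it is the locus where lifts of the functions $\pi_r^*((\ell,v_i)/\lambda_j)$ have absolute value at most $|p|^r$.

Write $\mf U_\cap=\bigcap_j\mf U_j$ and $\mc U_\cap=\bigcap_j\mc U_j$, and put
\[
B_0=H^0(\mf U_\cap,\rho_*\mc G),\qquad B=H^0(\mc U_\cap,\rho_*\mc G_\eta).
\]
We take $B$ over $C$, so that it is a Banach space. Since $\mc U_\cap$ is a Weierstrass domain in $\mf U_{\cap,\eta}$, the $C$-span of the image of $B_0$ is dense in $B$. The submodule $\mc O^+(\mc U_\cap)B_0$ is open in $B$, by the open mapping theorem.

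An element $\alpha\in B$ is a \v Cech cochain of top degree for the cover $(\rho^{-1}\mc U_j)_j$. It therefore defines a class $[\alpha]\in H^e(\rho^{-1}\mc U,\Omega^e_c)$.

\begin{Lem}\label{lem:cech}
Every class in $H^e(\rho^{-1}\mc U,\Omega^e_c)$ has the form $[\alpha]$ with $\alpha\in B$.
\end{Lem}

\begin{proof}
The cover $(\mc U_j)_j$ is affinoid, so $B$ surjects onto $H^e(\mc U,\rho_*\mc G_\eta)$. The boundary of $X^*$ has dimension at most $1$. The quotient $\rho_*\Omega^e_c/\rho_*\mc G_\eta$ is supported there, and $e\geq3$. So $B$ surjects onto $H^e(\mc U,\rho_*\Omega^e_c)$.

By the Leray spectral sequence, it remains to show that $H^{e-i}(\mc U,R^i\rho_*\Omega^e_c)=0$ for $i>0$. If $i\leq e-2$, this holds because the sheaf is supported on the boundary. If $i\geq e-1$, then $e+i>n$, because $e\geq g+2$. The sheaf is then zero by Steenbrink's theorem, which states that $R^i\rho_*(\Omega^a(\log\Delta)(-\Delta))=0$ for $a+i>n$ \cite[Theorem 2]{St}.
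\end{proof}

\subsubsection{}
Let $Z$ be a special cycle with $\phi(Z)\neq0$. Choose a normal projective model $\mf Z$ of $\Zb$, over a finite extension of $E$, with a map $u:\mf Z\to\mf X$.

\begin{Lem}\label{lem:oncycle}
We have $\mc J\mc O_{\mf Z}=p^r\mc O_{\mf Z}$. The tuple $x\gamma$ consists of sections of $u^*\mf W$, and it is congruent to $v$ modulo $p^r$.
\end{Lem}

\begin{proof}
Since $\mf Z$ is normal, integrality and divisibility by $p^r$ can be tested on the $C$-points of the dense open subset $Z$. Lift such a point to a point $[z,h]$ of infinite level. We have $h_\p^{-1}x\in S_\phi$, so $h_\p^{-1}x\gamma\equiv v$ modulo $p^r$ by \eqref{eq:support}. All the claims now follow from \eqref{eq:special} and the last sentence of Proposition \ref{prop:model}.
\end{proof}

In particular, the open sets $u^{-1}\rho^{-1}\mf U_j$ cover $\mf Z$. Let $\beta$ be the constant of Lemma \ref{lem:trace} for $\mc G$. It does not depend on $Z$.

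\begin{Lem}\label{lem:bounded}
The map $\alpha\mapsto\Theta([\alpha],\phi)$ is continuous from $B$ to the bounded series with the supremum norm.
\end{Lem}

\begin{proof}
Let $\alpha_0\in B_0$, and let $f\in\mc O^+(\mc U_\cap)$ be defined over a finite extension of $E$. Take $\mf Z$ over this extension. By normality, $f$ pulls back to a regular function on $u^{-1}\rho^{-1}\mf U_\cap$. So $f\alpha_0$ defines a class in $H^e(\mf Z,u^*\mc G)$, and Lemma \ref{lem:trace} gives $|\int_Z[f\alpha_0]|\leq|p|^{-\beta}$.

Such $f$ are dense in $\mc O^+(\mc U_\cap)$, and each single functional $\int_Z$ is continuous on $B$. Hence all the $\int_Z$ are bounded by $|p|^{-\beta}$ on the open submodule $\mc O^+(\mc U_\cap)B_0$. The ultrametric inequality then bounds every coefficient of the series by $|p|^{-\beta}\sup|\phi|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
The space $\mc P$ is linear and closed. By Lemmas \ref{lem:cech} and \ref{lem:bounded}, we may therefore assume that $c=[\alpha]$ with $\alpha\in B_0$.

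Let $m\geq1$. The sheaf $\mc G/\mc J^m\mc G$ is supported in $\bigcup_j\rho^{-1}\mf U_j$, so $\alpha$ defines a class in $H^e(\mf X,\mc G/\mc J^m\mc G)$. For sufficiently divisible $N$, Proposition \ref{prop:lift} lifts it to a class
\[
c_N\in H^e(\mf X,\mc E_{N+1}\otimes\mc F).
\]
Let $\phi(Z)\neq0$. By Lemma \ref{lem:oncycle}, the section $s_{x\gamma}$ is a lift of $s_v$ on $\mf Z$, and $\mc J^m\mc O_{\mf Z}=p^{rm}\mc O_{\mf Z}$. So $s_{x\gamma}^N$ reduces modulo $p^{rm}$ to the pullback of $s_v^N$. It follows that the two classes
\[
u^*[\alpha],\quad s_{x\gamma}^N(u^*c_N)\ \in\ H^e(\mf Z,u^*\mc G)
\]
have the same image in $H^e(\mf Z,u^*\mc G/p^{rm})$. The space underlying $\mf Z$ has dimension $e$, so $H^e(\mf Z,-)$ is right exact. The difference of the two classes is therefore divisible by $p^{rm}$.

We have $s_{x\gamma}=\det(\gamma)s_x$. Lemma \ref{lem:trace} now shows that every coefficient of
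\[
\Theta([\alpha],\phi)-\det(\gamma)^N\,\Theta_N(c_N,\phi)
\]
has absolute value at most $|p|^{rm-\beta}\sup|\phi|$. By GAGA and Proposition \ref{prop:coherentFM}, the series $\Theta_N(c_N,\phi)$ is a cusp form of weight $k_N$ and tame level $M$. Since $m$ was arbitrary, $\Theta([\alpha],\phi)\in\mc P$.
\end{proof}

\section{The general case}\label{sec:general}
We now allow arbitrary $V$ and $1\leq g\leq n$. In \S\ref{ss:product} we compute the effect of adding a definite space. In \S\ref{ss:proofs} we prove the results of the introduction.

\subsection{A product formula}\label{ss:product}
Let $W$ be a totally positive definite quadratic space over $F$, and put $V'=V\oplus W$. We mark the objects attached to $V'$ with a prime. For a Schwartz function $\psi$ on $W(\A_{F,f})^g$, let
\[
\theta_\psi=\sum_{w\in W^g}\psi(w)q^{Q(w)}
\]
be its theta series. If $\phi$ is regular, then so is $\phi'=\phi\otimes\psi$.

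Choose a neat $K'$ that fixes $\phi'$, and shrink $K$ so that $K\subset K'$. As in \S\ref{ss:local}, this only scales $\Theta(c,\phi)$. The finite map $i:X\to X'$ extends to the minimal compactifications. After refining $\Xb$, it also extends to the toroidal ones, and $i^{-1}(\Delta')=\Delta$ as sets.

\begin{Prop}\label{prop:product}
Let $\phi$, $\mc U$ and $c$ be as in Theorem \ref{thm:A}. There are an open neighborhood $\mc U'$ of $\mc I_{\phi'}$ and a class $i_*c\in H^{n'-g}(\rho'^{-1}\mc U',\Omega_c^{n'-g})$ such that
\[
\Theta(i_*c,\phi')=\Theta(c,\phi)\cdot\theta_\psi .
\]
\end{Prop}

\begin{proof}
Put $\mc U'=X'^*\setminus i(X^*\setminus\mc U)$. This set is open because $i$ is proper, and $i^{-1}\mc U'\subset\mc U$. By (H3), the period of a point in the image of $i$ is a line in $V\otimes_FC$. Such a line is orthogonal to $x+w$, with $w\in W_\p^g$, only if it is orthogonal to $x$. So $i^{-1}\mc I_{\phi'}\subset\mc I_\phi$, and hence $\mc I_{\phi'}\subset\mc U'$.

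The sheaf $\Omega_c^{n-g}$ is the Serre dual of $\Omega^g(\log\Delta)$. Pullback of logarithmic $g$-forms therefore dualizes to a Gysin morphism
\[
Ri_*\Omega^{n-g}_{c,\Xb}[n]\to\Omega^{n'-g}_{c,\Xb'}[n'],
\]
which is compatible with the usual Gysin morphism for regular forms. Its analytification over $\rho'^{-1}\mc U'$ defines $i_*c$.

Let $\phi'(Z')\neq0$. Let $S'$ be the image of $\Zb'$ in $\Xb'$, and put $S=i^{-1}(S')$. A class defined near $S'$ restricts to the infinitesimal neighborhoods of $S'$, where it is algebraic by GAGA. It can thus be paired with $H^g_{S'}(\Xb',\Omega^g)$, and $\int_{Z'}$ is the pairing with the cycle class of $\Zb'$. For these pairings, $i_*$ is adjoint to
\[
i^*:H^g_{S'}(\Xb',\Omega^g)\to H^g_S(\Xb,\Omega^g).
\]
Cycle classes with supports are compatible with refined pullback \cite[Theorem 3.1.8]{CR}. Hence $\int_{Z'}i_*c$ is the integral of $c$ over the refined pullback $i^![\Zb']\in\operatorname{CH}_{n-g}(S)$. Sections of $\Omega_c^{n-g}$ pull back to zero on any subvariety of $\Delta$. So cycles contained in $\Delta$ contribute nothing, and it suffices to compute the pullback over $X$.

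The union over $Z'\in\mc Z'(T')$ of the fiber products $X\times_{X'}Z'$ is
\[
G(\Q)\backslash\{(z,h,x,w)\in\mc D\times G(\A_f)\times V^g\times W^g:\ z\perp x,\ Q(x)+Q(w)=T'\}/K .
\]
The weight of a component is $\phi(h^{-1}x)\psi(w)$. If this weight is nonzero, then $x$ is linearly independent, by regularity. As $z\perp x$, it follows that $Q(x)\gg0$. The conormal directions $(x_j+w_j)\otimes\omega$ of $Z'$ restrict to the independent directions $x_j\otimes\omega$ on $X$, so the intersection is transverse. The weighted pullback is therefore
\[
\sum_{w\in W^g}\psi(w)\sum_{Z\in\mc Z(T'-Q(w))}\phi(Z)Z ,
\]
where only those $w$ with $T'-Q(w)\gg0$ occur. This is the required formula.
\end{proof}

\subsection{Proofs of the main results}\label{ss:proofs}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Diagonalize $(V_\p,-Q)$, and replace each diagonal entry by a totally positive element of $F$ in the same square class of $F_\p$. This gives a totally positive definite space $W$ of dimension $n+2$. The space $V'=V\oplus W$ is split at $\p$, and $n'=2n+2\geq2g+2$. By Theorem \ref{thm:split} and Proposition \ref{prop:product}, for every $\psi$ the series $\Theta(c,\phi)\theta_\psi$ lies in the space $\mc P$ attached to $V'$ and $\phi\otimes\psi$.

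Let $A=\{a\in\Z^p:\sum_ja_j=0\}$, with the bilinear form $\frac12\sum_ja_jb_j$. Let $L$ be the tensor product over $\Z$ of $A$ with an $\mc O_F$-lattice in $W$. The cyclic shift is an isometry of $L$ of order $p$ with no nonzero fixed vector. So the theta series $\vartheta=\sum_{w\in L^g}q^{Q(w)}$, of weight $\kappa=(p-1)(n+2)/2$, satisfies $\vartheta\equiv1\pmod p$. In particular, $\vartheta$ is a unit in the ring of bounded series.

The vector $(1,-1,0,\dots,0)\in A$ has norm $1$, so $L\otimes\Q\simeq W\oplus W_1$ for some $W_1$. Writing the characteristic function of $\widehat L^g$ as a finite sum of products gives $\vartheta=\sum_j\theta_{\psi_j}\theta_{\chi_j}$. Here $\psi_j$ is a Schwartz function for $W$, and $\chi_j$ is one for $W_1$. Thus
\[
\Theta(c,\phi)\,\vartheta=\sum_j\big(\Theta(c,\phi)\theta_{\psi_j}\big)\theta_{\chi_j}.
\]
This shows that $\Theta(c,\phi)$ is bounded.

For sufficiently divisible $N$, choose cusp forms $h_{j,N}$ of weight $k'_N$ that are as close as we wish to $\Theta(c,\phi)\theta_{\psi_j}$. Then
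\[
\vartheta^{N-1}\sum_jh_{j,N}\,\theta_{\chi_j}
\]
is a cusp form close to $\Theta(c,\phi)\vartheta^N$. Its weight is $1+n/2+N(\kappa+1)$ at $\sigma$, and $1+n/2+N\kappa$ at the other places. Its tame level depends only on $\phi$, the $\psi_j$ and the $\chi_j$. Finally, $\vartheta^N$ tends to $1$ uniformly as $N$ becomes more divisible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The hypothesis implies that $\phi$ is regular. For $x\in S_\phi$, the two isotropic lines in $x^\perp$ are defined over $F_\p$. So $\mc I_\phi\subset X^{\ord}$, and the CM points lie in $X^{\ord}$ by Lemma \ref{lem:confined}. If $f$ is analytic near $X^{\ord}$ and vanishes on the boundary, then it is a section of $\Omega^0_c=\mc O(-\Delta)$, and Theorem \ref{thm:A} applies. Such functions are dense in $\mc A_K$. Every coefficient of $\Theta(f,\phi)$ is bounded by $\|f\|\sup|\phi|$. The $p$-adic cusp forms of given weight and tame level are closed under uniform limits, so the result follows.
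\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:yoshida}]
Take $V=M_2(\Q)$ with the determinant form, so that $G$ is the group of pairs in $\operatorname{GL}_2\times\operatorname{GL}_2$ with equal determinants. Let $K$ be a neat principal congruence subgroup of level prime to $p$. Then $X$ is a finite \'etale cover of the moduli stack of pairs $(E_1,E_2)$. Under this description, the lattice vectors orthogonal to $z$ are the homomorphisms $E_1\to E_2$, and $Q$ is the degree.

Let $\phi$ be the characteristic function of the set of $x\in M_2(\widehat\Z)^2$ with $-\det(2Q(x_p))\in(\Z_p^\times)^2$. For such $x$, the span of $x_p$ is a hyperbolic plane, and hence so is its orthogonal complement. The function $f_1\boxtimes f_2$ lies in $\mc A_K$. The series $\Theta(f_1\boxtimes f_2,\phi)$ is $\sum_Ta_Tq^T$ multiplied by the degree of the cover. Now apply Theorem \ref{thm:B}.
\end{proof}

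\section{Relation to \texorpdfstring{$p$}{p}-adic \texorpdfstring{$L$}{L}-functions}\label{sec:L}
We finish with two illustrations of Theorem \ref{thm:B}.

\subsection{Negative powers of Maass--Shimura operators}
Let $F=\Q$, $n\geq3$ and $p>2$, and let $K_p$ be hyperspecial. By \cite{GHH}, the algebra $\operatorname{Cont}(\mf u_\mu^*,\Z_p)$ acts on the functions on the ordinary Igusa tower, semilinearly for the Levi subgroup. Here $\mf u_\mu^*$ is a lattice of rank $n$. It carries a quadratic form $\ms q$, which acts as the Maass--Shimura operator that raises scalar weights by $2$. For a holomorphic cusp form $h$ of weight $2k$, the element
\[
f=\big(\mathbf 1_{\ms q\in\Z_p^\times}\cdot\ms q^{-k}\big)\,h
\]
is invariant under the Levi subgroup. Its Fourier coefficients are multiples of those of $h$, so it is cuspidal and lies in $\mc A_K$. It is the analogue of \eqref{eq:negative}.

The sums of $f$ over CM cycles are the values, at a negative exponent, of $p$-adic families that interpolate CM periods of the derivatives of $h$. Theorem \ref{thm:B} shows that these values, for the various imaginary quadratic fields in which $p$ splits, are the coefficients of a single $p$-adic Siegel form.

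\subsection{Bessel periods of \texorpdfstring{$p$}{p}-adic Yoshida lifts}
Take the setting of Corollary \ref{cor:yoshida}. Let $-d<-4$ be a fundamental discriminant in which $p$ splits. For an ideal class $\mf a$, let $T_{\mf a}$ be the corresponding binary form, and let $E_{\mf a}$ be the corresponding CM elliptic curve.

A lattice $\operatorname{Hom}(E_1,E_2)$ that represents $T_{\mf a}$ is isometric to it. This happens exactly when $(E_1,E_2)=(E_{\mf b},E_{\mf a^{\pm1}\mf b})$ for some class $\mf b$. Hence
\[
a_{T_{\mf a}}=\tfrac12\sum_{\mf b}f_1(E_{\mf b})\big(f_2(E_{\mf a\mf b})+f_2(E_{\mf a^{-1}\mf b})\big).
\]
For a class group character $\chi$, put $P_\chi(f)=\sum_{\mf b}\chi(\mf b)f(E_{\mf b})$. The Bessel periods of the lift are then
\[
\sum_{\mf a}\chi(\mf a)\,a_{T_{\mf a}}=\tfrac12\big(P_{\chi^{-1}}(f_1)P_\chi(f_2)+P_\chi(f_1)P_{\chi^{-1}}(f_2)\big).
\]
When $f_i$ comes from an eigenform as in \eqref{eq:negative}, the numbers $P_\chi(f_i)$ are the CM sums studied in \cite{BDP}. Under the hypotheses of that paper, such sums are square roots of anticyclotomic $p$-adic $L$-values, and are expressed through $p$-adic Abel--Jacobi images of Heegner cycles. Corollary \ref{cor:yoshida} is thus a genus two analogue of the Gross--Kohnen--Zagier theorem for products of two such invariants.

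\end{document}
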